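\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,mathtools,bm,bbm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[The Weinrib--Halperin criterion above six dimensions]{The Weinrib--Halperin criterion for Gaussian level-sets above six dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

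\begin{abstract}
We study percolation on level-sets of stationary Gaussian fields on $\Z^d$, $d>6$, whose covariance decays like $|x|^{-a}$. The criterion of Weinrib and Halperin (1983) predicts mean-field critical behavior when $a>4$, and its failure when $a<4$. We prove that $4$ is the correct threshold for sufficiently spread-out models. For every $d>6$, every $a>4$ and a general class of connection rules, we show that
\begin{enumerate}
\item the expected cluster volume is of order $(h-h_*)^{-1}$ as the level $h$ decreases to the critical level $h_*$;
\item the critical cluster has at least $n$ vertices with probability of order $n^{-1/2}$, so that the phase transition is continuous;
\item the one-arm and correlation length exponents are arbitrarily close to $2$ and $\frac12$.
\end{enumerate}
When $a<4$, the last property is impossible. As an application, in every dimension $d>6$ the discrete Gaussian free field on a subdivided spread-out lattice has the same volume exponent as its exactly solvable counterpart on the metric graph. The main new ingredient is a pointwise concentration bound, uniform up to criticality, for connecting probabilities conditioned on the correlated part of the field.
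\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

The goal of this paper is to decide which Gaussian percolation models share the high-dimensional critical behavior of the Gaussian free field (GFF) on metric graphs. We begin by recalling the latter model. Let $\phi$ be the discrete GFF on a transient weighted graph, and extend it to the edges by independent Brownian bridges. Given $\phi$, an edge $\{x,y\}$ of conductance $c_{xy}$ lies entirely above the level $h$ with probability
\begin{equation}\label{lupu_rule}
1-\exp\big(-2c_{xy}(\phi_x-h)_+(\phi_y-h)_+\big).
\end{equation}
Lupu \cite{Lupu} showed that on $\Z^d$ this model is critical at $h=0$, where its clusters are those of a loop soup. Write $\cC$ for the cluster of the origin $\bm 0$, $|\cC|$ for the number of lattice points in it, and $B(N):=[-N,N]^d\cap\Z^d$. Cai and Ding \cite{CDhigh} proved that when $d>6$,
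\begin{equation}\label{metric_high}
\PP\big(\cC\not\subset B(N)\big)\asymp N^{-2}\quad\text{and}\quad\PP\big(|\cC|\ge n\big)\asymp n^{-1/2}.
\end{equation}
These are the mean-field exponents of Bernoulli percolation. In \cite{CDiic} they constructed the incipient infinite cluster for all $d\neq6$ and showed that its volume growth exponent is $(\frac d2+1)\wedge4$. For $3\le d\le5$, the near-critical exponents were studied in \cite{DPR} and the scaling limit was obtained in \cite{CDlimit}.

All these results use the fact that the field vanishes on the boundary of every critical cluster. This property is lost as soon as one changes the Gaussian field, or replaces (\ref{lupu_rule}) by another rule such as keeping the vertices with $\phi_x\ge h$. For the resulting models, the existence and the sharpness of the phase transition are well understood \cite{BLM,RS,DGRS,Mui}. For their critical behavior, the guiding principle is the extension of the Harris criterion \cite{Harris} by Weinrib and Halperin \cite{WH,Weinrib}. It asserts that correlations decaying like $|x|^{-a}$, with $a<d$, leave the exponents unchanged if $a\nu>2$ and change them if $a\nu<2$. Here $\nu$ is the correlation length exponent of the uncorrelated model, which equals $\frac12$ above six dimensions.

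\begin{conjecture}\label{conj}
Let $d>6$. Level-set percolation of a Gaussian field with covariance of order $|x|^{-a}$ has mean-field critical behavior if $a>4$, and does not if $a<4$.
\end{conjecture}

For the GFF one has $a=d-2$, and the threshold $a=4$ is reached exactly at $d=6$. Conjecture \ref{conj} thus says that (\ref{metric_high}) owes nothing to the solvability of the metric graph.

\subsection{The model}
As in the work of Hara and Slade \cite{HS} on Bernoulli percolation, we reach all dimensions $d>6$ by letting the edges be long. For an integer $L\ge1$, we write $x\sim y$ if $0<|x-y|_\infty\le L$, and we denote the degree by $\Omega:=(2L+1)^d-1$. The model is specified by a centered Gaussian field $\phi$ on $\Z^d$ and a \textit{rule} $q:\R^2\to[0,1]$. Given $\phi$, each edge $\{x,y\}$ with $x\sim y$ is open independently with probability
\begin{equation}\label{model}
q(\phi_x-h,\phi_y-h).
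\end{equation}
Both $\phi$ and $q$ may depend on $L$. We assume that the field satisfies the following, with constants $a$ and $A$ that do not depend on $L$.
\begin{enumerate}
\item[(F1)] The law of $\phi$ is invariant under the automorphisms of $\Z^d$, and $|\E[\phi_{\bm0}\phi_x]|\le A(1+|x|)^{-a}$.
\item[(F2)] $\phi=\xi+\psi$, where $\xi$ and $\psi$ are independent Gaussian fields and the $\xi_x$ are i.i.d.\ $N(0,A^{-1})$.
\item[(F3)] There is $c=c(L)>0$ such that for all large $r$, $\phi$ is the sum of two independent stationary Gaussian fields. The first has the form $\sum_yk(x-y)\cdot W_y$, with i.i.d.\ standard Gaussian vectors $W_y$ and a kernel $k$ supported in $B(r)$. The second has variance at most $r^{-c}$.
\end{enumerate}
Condition (F3) is a finite-range decomposition as in \cite{Mui}, and is used only in Section \ref{sec_sharp}. The rule is assumed to be symmetric, to be non-decreasing in each variable, to vanish when either variable is negative, and to satisfy for all $s,t\ge0$:
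\begin{enumerate}
\item[(Q1)] $q(s,t)\le A(1+s)\,q(1,t)$;
\item[(Q2)] $|\Omega q(s,t)-w(s)w(t)|\le\epsilon_L(1+s)^2(1+t)^2$, where $\epsilon_L\to0$ as $L\to\infty$.
\end{enumerate}
Here $w$ is a fixed non-decreasing function that vanishes on $(-\infty,0)$, with $w(1)>0$ and $\sup w>1$.

The simplest rule is $q(s,t)=\lambda\Omega^{-1}\one_{s,t\ge0}$ with $\lambda>1$. It describes the level-set $\{\phi\ge h\}$ on an independent spread-out random graph of mean degree $\lambda$. Another is (\ref{lupu_rule}) with $c_{xy}=\Omega^{-1}$. The nearest-neighbor GFF satisfies (F1)--(F3) with $a=d-2$, and there are admissible fields with covariance of order $|x|^{-a}$ for every $a>0$ (see Section \ref{sec_examples}).

\subsection{Main results}
Let $\PP_h$ be the law of the model at level $h$. We denote $\theta_h(N):=\PP_h(\cC\not\subset B(N))$ and $h_*:=\inf\{h:\PP_h(|\cC|=\infty)=0\}$.

\begin{theorem}\label{thm_main}
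Let $d>6$, $a>4$ and $\eta\in(0,\frac12)$. For all sufficiently large $L$, $h_*$ is finite and there exist $C,c>0$ (depending on $L$) such that the following hold.
\begin{enumerate}
\item For $h_*<h\le h_*+c$,
\begin{equation}\label{thm_chi}
c(h-h_*)^{-1}\le\E_h|\cC|\le C(h-h_*)^{-1}.
\end{equation}
\item For all $n\ge1$ and $x\neq\bm0$,
\begin{equation}\label{thm_vol}
cn^{-1/2}\le\PP_{h_*}(|\cC|\ge n)\le Cn^{-1/2}\quad\text{and}\quad\PP_{h_*}(\bm0\lr x)\le C|x|^{2-d+\eta}.
\end{equation}
Moreover, $\PP_h(|\cC|=\infty)\le C(h_*-h)$ for all $h\le h_*$.
\item For $h_*\le h\le h_*+c$ and $N\ge1$,
\begin{align}
&\text{when }N\le(h-h_*)^{-\frac12+\eta},&&cN^{-2-\eta}\le\theta_h(N)\le CN^{-2+\eta};\label{thm_arm}\\
&\text{when }N\ge(h-h_*)^{-\frac12-\eta},&&\theta_h(N)\le CN^{-10}.\label{thm_far}
\end{align}
\end{enumerate}
\end{theorem}

In particular, the phase transition is continuous, and the triangle condition holds (take $\eta<\frac13$). The next statement shows that the condition $a>4$ cannot be relaxed. It is the easy half of the criterion, and follows from the change of measure of \cite{CCFS} (see \cite{DM} for Gaussian versions).

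\begin{proposition}\label{prop_converse}
Suppose that $0<a<4\wedge d$ and that the spectral density of $\phi$ is at least $c|k|^{a-d}$ on $[-\pi,\pi]^d$. Then for every $L$ and every $\eta<(\frac2a-\frac12)\wedge\frac12$, Item (3) of Theorem \ref{thm_main} is false.
\end{proposition}

Our class also contains ordinary vertex level-sets of a discrete GFF. Let $\mathbb G_L$ be the periodic graph obtained from $(\Z^d,\sim)$ by replacing each edge with a path of $\Omega$ edges. It has bounded degrees and is quasi-isometric to $\Z^d$. We give all its edges unit conductance.

\begin{corollary}\label{cor_gff}
For every $d>6$, $\eta\in(0,\frac12)$ and all sufficiently large $L$, the level-sets $\{v\in\mathbb G_L:\phi_v\ge h\}$ of the discrete GFF on $\mathbb G_L$ satisfy all conclusions of Theorem \ref{thm_main}. For $3\le d\le5$, Item (3) fails for every $L$ and all small $\eta$.
\end{corollary}

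\begin{remark}[what is not proved]
The exponents in (\ref{thm_chi}) and in the first part of (\ref{thm_vol}) are exact. The spatial exponents are determined only up to an error $\eta$, which can be made arbitrarily small by increasing $L$. We do not obtain a linear lower bound on $\PP_h(|\cC|=\infty)$. We do not treat $L=1$, the marginal case $a=4$, or the values of the exponents when $a<4$.
\end{remark}

\textbf{Idea of the proof.} Given $\psi$, the model is a product measure, so the van den Berg--Kesten (BK) inequality bounds disjoint connections by products of conditional connecting probabilities. To average such products over $\psi$ we need their moments. The natural estimate for one moment involves higher moments, and the resulting hierarchy does not close. The reason is that $\psi$ has rare regions which are locally supercritical.

We avoid the hierarchy by Gaussian isoperimetry. Outside an event of probability $e^{-cK^2}$, the field $\psi$ is a well-behaved field plus a function $f$ whose $\ell^{2d/a}$-norm is at most $K$. Where $f$ is small, its effect is a convergent series precisely because $\frac{2d}a<\frac d2$, that is, $a>4$. The remaining vertices are so few that a path using them must make two long jumps between them. This yields Proposition \ref{prop_conc}. It follows that the averaged two-point function solves a Riccati equation up to a small error, and we iterate this equation up to the critical point.

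\textbf{Related results.} The differential inequalities behind the Riccati equation go back to Aizenman and Newman \cite{AN}. The idea of replacing the lace expansion by such inequalities and an effective random walk is due to Duminil-Copin and Panis \cite{DP} and to Duminil-Copin, Markar, Panis and Slade \cite{DMPS}. Section \ref{sec_induction} is modeled on these works, which rely on correlation inequalities that are unavailable after averaging over $\psi$. In Section \ref{sec_exponents} we use the relative entropy method of \cite{DM,Hut} and adapt the sharpness argument of Muirhead \cite{Mui}. Critical exponents for the discrete GFF on regular trees were found in \cite{CL}, and the Weinrib--Halperin criterion was studied for a hierarchical pinning model in \cite{BT}.

\textbf{Statements about constants.} The letters $C$ and $c$ denote positive constants whose values may vary, while $C_1,C_2,C_3$ and $M$ stay fixed. Until the end of Section \ref{sec_induction}, constants depend only on $d,a,A,w,\eta$, and $\epsilon$ denotes a quantity that tends to $0$ as $L\to\infty$, uniformly in all other variables. We always assume that $L$ is large. The notation $F\asymp G$ means $cG\le F\le CG$.

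\subsection{Organization of the paper}
Section \ref{sec_prelim} sets up the notation. The concentration bound is proved in Section \ref{sec_conc}, and the Riccati equation in Section \ref{sec_riccati}. Section \ref{sec_induction} contains the induction on scales. In Section \ref{sec_exponents} we deduce Theorem \ref{thm_main}, Proposition \ref{prop_converse} and Corollary \ref{cor_gff}.

\section{Preliminaries}\label{sec_prelim}

Decreasing $a$ weakens (F1), and decreasing $\eta$ strengthens Theorem \ref{thm_main}. We may therefore assume $4+2\eta<a<d$ and $\eta<\frac13$, and it suffices to prove the upper bound in (\ref{thm_arm}) with $4\eta$ in place of $\eta$. We fix
\[
\sigma:=\eta/3\quad\text{and}\quad m:=\lceil12/\eta\rceil.
\]

\subsection{Marks and connecting probabilities}
We use the increasing parameter $u:=-h$, and from now on write $\PP_u$ for the law at level $-u$. We call $\alpha_x:=\phi_x+u$ the \textit{mark} of $x$, and denote $[s]:=1+s_+$. An edge $e=\{x,y\}$ is open if $U_e<q(\alpha_x,\alpha_y)$, where the $U_e$ are independent and uniform on $[0,1]$. By (Q1) and (Q2),
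\begin{equation}\label{q_bound}
\Omega q(s,t)\le C[s][t]\quad\text{and}\quad w(s)\le C[s].
\end{equation}
Let $\beta(u):=\E[w(\phi_{\bm0}+u)^2]$. The variance of $\phi_{\bm0}$ lies in $[A^{-1},A]$. Hence $\beta$ is smooth and increasing, $\beta(-\infty)=0$, and $\beta(\bar u)\ge1+c$ for some constant $\bar u$. On $\{u\le\bar u:\beta(u)\ge\frac14\}$ we have $|u|\le C$ and $\beta'(u)\asymp1$. In Sections \ref{sec_prelim}--\ref{sec_induction} we only consider $u\le\bar u$.

Let $V\subset\Z^d$ be finite, and restrict all paths to $V$. We write $\PP^\psi$ and $\E^\psi$ for conditioning on $\psi$, and $\|\cdot\|_p$ for the norm in $L^p(\PP)$. For distinct $x,y\in V$, define
\begin{gather*}
g(x,s;y,t):=\PP^\psi(x\lr y\mid\alpha_x=s,\alpha_y=t),\\
T(x,y):=\Omega w(1)^{-2}g(x,1;y,1),\qquad\tau^V_u(x,y):=\E[T(x,y)].
\end{gather*}
We set $T(x,x):=0$. The kernel $T$ is non-decreasing in $\psi$, $u$ and $V$. Let $\tau_u(x)$ be the limit of $\tau_u^V(\bm0,x)$ as $V\uparrow\Z^d$. As $u\to-\infty$, only the direct edge survives, so $T(x,y)$ decreases to $\tau_{-\infty}(x-y)$, where
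\begin{equation}\label{tau_init}
\tau_{-\infty}(x):=\Omega q(1,1)w(1)^{-2}\one_{x\sim\bm0},\qquad\Omega q(1,1)w(1)^{-2}\to1.
\end{equation}

If the probabilities of independent events are each multiplied by at most $\lambda\ge1$, then so is the probability of their union. Applying this with (Q1) to the edges at $x$, and then to those at $y$, we get
\begin{equation}\label{mark_bound}
g(x,s;y,t)\le C[s][t]\,\Omega^{-1}T(x,y).
\end{equation}

\textbf{Diagrams.} Let $H$ be a finite graph, and place each vertex $i$ of $H$ at a point $x_i\in V$ (the points need not be distinct). We say that $H$ is \textit{realized} if for each edge $ij$ of $H$ with $x_i\neq x_j$ there is an open path from $x_i$ to $x_j$, with the following properties. The paths share no edge, and an interior vertex of one path lies on no other path and is none of the $x_i$. Given $\psi$ and the marks of the $x_i$, these paths are certified by disjoint sets of the independent variables $\xi_v$ and $U_e$. The BK inequality (see \cite{AGH} for continuous variables) and (\ref{mark_bound}) give
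\begin{equation}\label{BK}
\PP^\psi\big(H\text{ is realized}\mid(\alpha_{x_i})_i\big)\le\prod\nolimits_{ij:\,x_i\neq x_j}C[\alpha_{x_i}][\alpha_{x_j}]\,\Omega^{-1}T(x_i,x_j).
\end{equation}

\subsection{Majorants}
We measure distances by $\jb x:=1+|x|/L$, and normalize sums by $\Omega$:
\[
F\star G(x):=\Omega^{-1}\sum\nolimits_zF(z)G(x-z),\qquad\|F\|_{(p)}:=\Big(\Omega^{-1}\sum\nolimits_z|F(z)|^p\Big)^{1/p}.
\]
A function $\Theta:\Z^d\to(0,\infty)$ is \textit{regular} if it is a non-increasing function of $\jb x$ and $\jb x^{d+m}\Theta(x)$ is a non-decreasing function of $\jb x$. The minimum of two regular functions is regular. One of $\jb{x-z}$ and $\jb{z-y}$ is at least $\frac12\jb{x-y}$, so a regular $\Theta$ satisfies
\begin{equation}\label{3G}
\Theta(x-z)\Theta(z-y)\le C\Theta(x-y)\big[\Theta(x-z)+\Theta(z-y)\big].
\end{equation}
In particular, $\Theta\star\Theta\le C\|\Theta\|_{(1)}\Theta$. Let
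\[
\Theta_*(x):=C_2\jb x^{2-d+\eta}\quad\text{and}\quad\Lambda(x):=\jb x^{4-d+2\eta},
\]
where $C_2$ will be chosen in Section \ref{sec_induction}. Since $d>6+3\eta$, there is $C_3=C_3(d,\eta)\ge1$ such that
\begin{equation}\label{conv}
\Theta_*\star\Theta_*\le C_3C_2^2\Lambda\quad\text{and}\quad\Lambda\star\Theta_*\le C.
\end{equation}
A \textit{majorant} is a regular function $\Theta\le\Theta_*$ with $\Theta(\bm0)\ge1$. Given a majorant, we denote $\Gamma(x):=\one_{x=\bm0}+\Omega^{-1}\Theta(x)$. By regularity, (\ref{3G}) and (\ref{conv}),
\begin{equation}\label{maj}
(\Theta\Lambda)\star\Theta\le C\Theta,\qquad\Theta\le C\,\Theta\star\Theta,\qquad\sum\nolimits_{v\sim z}\Gamma(b-v)\le C\Theta(b-z).
\end{equation}

\section{Concentration of conditional connecting probabilities}\label{sec_conc}

This section is devoted to the following proposition, which is the only place where we use $a>4$.

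\begin{proposition}\label{prop_conc}
Let $\Theta$ be a majorant, and suppose that $\tau^V_u(x,y)\le\Theta(x-y)$ for all $x,y\in V$. Then
\[
\|T(x,y)-\tau_u^V(x,y)\|_{40}\le\epsilon\,\Theta(x-y),\qquad\forall x,y\in V.
\]
\end{proposition}

We first prove a deterministic statement about perturbations of $\psi$. Let $p_0:=2d/a$. Since $a>4+2\eta$, we can fix $p_1\in(p_0,\frac d{2+\eta})$. The function $\Theta_*$ has bounded norm for the exponent conjugate to $p_1$. By (\ref{3G}) and H\"older's inequality, every $F\ge0$ thus satisfies
\begin{equation}\label{kato}
\Omega^{-1}\sum\nolimits_v\Theta(z-v)F(v)\Theta(v-z')\le C\|F\|_{(p_1)}\Theta(z-z').
\end{equation}
Let $\gamma_1:=\frac{4p_1}{p_1-p_0}$ and $\gamma_2:=\frac{2p_1+p_0}{p_1-p_0}$, and take $\kappa>0$ so small that
\begin{equation}\label{kappa}
(d+m+5)p_0\gamma_1\kappa+8\kappa\le\tfrac12.
\end{equation}
Fix distinct $x,y\in V$, and denote $r(z):=L+|z-x|\wedge|z-y|$ and $\rho(z):=r(z)^\kappa$. We say that $\psi$ is \textit{good} if
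\begin{equation}\label{good}
|\psi_z|\le\rho(z)\quad\text{and}\quad T(z,z')\le\rho(z)\rho(z')\Theta(z-z'),\qquad\forall z,z'\in V.
\end{equation}
We write $T^\psi$ when the dependence on $\psi$ matters.

\begin{lemma}\label{lem_perturb}
Let $\psi$ be good, let $K\ge\log L$, and let $f:V\to[0,\infty)$ satisfy $\sum_zf(z)^{p_0}\le K^{p_0}$. Then
\[
T^{\psi+f}(x,y)\le T^\psi(x,y)+\Delta(K)\Theta(x-y),
\]
where $\Delta(\log L):=L^{-1/2}$ and $\Delta(K):=CLK^C$ for $K>\log L$.
\end{lemma}

\begin{proof}
Note that $f\le K$. We split $f$ according to the exceptional set
\[
S:=\{z\in V:f(z)>LK^{-\gamma_2}\rho(z)^{-\gamma_1}\},
\]
and denote $f_1:=f\one_{S^c}$.

\textbf{Step 1: the effect of $f_1$.} Use the same edge variables under $\psi$ and $\psi+f_1$. Couple the old and new marks $\alpha_z,\alpha_z'$ maximally, independently over $z$, and call $z$ changed if $\alpha'_z\neq\alpha_z$. Let $\varphi$ be the density of $\xi_z$. Then
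\[
\E^\psi\big[[\alpha_z']^2;z\text{ is changed}\big]\le\int_0^{f_1(z)}\!\!\int_\R[s]^2|\varphi'(s-\psi_z-u-t)|\,ds\,dt\le CK^2\rho(z)^2f_1(z).
\]
Cut a new open path from $z$ to $z'$ at its changed interior vertices $z_1,\dots,z_n$. Each piece is open in the old configuration once its endpoints receive their new marks. We apply (\ref{BK}) to the pieces, and then (\ref{good}). With $F:=CK^2\rho^4f_1$, the paths with $n\ge1$ changed vertices contribute to $T^{\psi+f_1}(z,z')$ at most
\[
\rho(z)\rho(z')\,\Omega^{-n}\sum_{z_1,\dots,z_n}\Theta(z-z_1)F(z_1)\Theta(z_1-z_2)\cdots F(z_n)\Theta(z_n-z').
\]
By (\ref{kato}), this is at most $\rho(z)\rho(z')(C\|F\|_{(p_1)})^n\Theta(z-z')$. The choice of $\gamma_1$ and $\gamma_2$ gives
\[
\|F\|_{(p_1)}^{p_1}\le C\Omega^{-1}K^{2p_1}(LK^{-\gamma_2})^{p_1-p_0}\sum\nolimits_zf(z)^{p_0}\le CL^{p_1-d}.
\]
Since $d>2p_1$, we have $\|F\|_{(p_1)}\le C/L$. Summing over $n$, we obtain for all $z,z'\in V$,
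\begin{equation}\label{step1}
\begin{split}
T^{\psi+f_1}(z,z')&\le T^\psi(z,z')+CL^{-1}\rho(z)\rho(z')\Theta(z-z')\\
&\le2\rho(z)\rho(z')\Theta(z-z').
\end{split}
\end{equation}

\textbf{Step 2: the effect of $S$.} We now work under $\psi+f$. Paths from $x$ to $y$ with no interior vertex in $S$ contribute at most $T^{\psi+f_1}(x,y)$. For any other path, let $z^*$ maximize $r$ among its interior vertices in $S$, and let $R$ be the power of $2$ with $R/2<r(z^*)\le R$. The bound on $\sum f^{p_0}$ implies
\[
|S\cap\{r\le R\}|\le N:=(K^{\gamma_2+1}R^{\gamma_1\kappa})^{p_0}.
\]
Hence $S$ cuts the path into at most $2N$ pieces. Call the distance between the endpoints of a piece its span. Some piece has span at least $|x-y|/(2N)$. In addition, on each side of $z^*$ some piece has span at least $(r(z^*)-L)/(2N)$. We can therefore select two \textit{different} pieces, with endpoints $z_1,z_2$ and $z_3,z_4$, such that
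\[
\jb{z_1-z_2}\ge\frac{\jb{x-y}}{2N}\quad\text{and}\quad\jb{z_3-z_4}\ge\frac R{4NL}.
\]
It follows that $\Theta(z_1-z_2)\le CN^{d+m}\Theta(x-y)$ and $\Theta(z_3-z_4)\le CNL/R$.

There are at most $(N+2)^4$ choices for the four endpoints, and the product of their factors $[\alpha_{z_i}]$ has conditional mean at most $C(KR^\kappa)^4$. The interiors of the pieces avoid $S$, so (\ref{step1}) applies to them. By (\ref{BK}) and (\ref{kappa}), the paths with a given $R$ contribute to $T^{\psi+f}(x,y)$ at most
\[
CN^{d+m+5}K^4R^{8\kappa}LR^{-1}\Theta(x-y)\le CK^CLR^{-1/2}\Theta(x-y).
\]
Summing over $R$ and using (\ref{step1}), we arrive at
\[
T^{\psi+f}(x,y)\le T^\psi(x,y)+C\big[L^{2\kappa-1}+K^CL(\min\nolimits_Sr)^{-1/2}\big]\Theta(x-y).
\]
This proves the claim for $K>\log L$. Every $z\in S$ satisfies $r(z)^{\gamma_1\kappa}>LK^{-\gamma_2-1}$, and $\gamma_1\kappa\le\frac15$ by (\ref{kappa}). When $K=\log L$, this forces $\min_Sr\ge L^4$, and the claim follows in this case too.
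\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_conc}]
Let $p:=40\vee\frac{d+1}\kappa$. We first work under the additional assumption
\begin{equation}\label{apriori}
\|T(z,z')\|_p\le3\Theta(z-z'),\qquad\forall z,z'\in V.
\end{equation}
Since $\sum_zr(z)^{-d-1}\le C/L$, Markov's inequality and a Gaussian tail bound show that $\psi$ is good with probability at least $1-\frac1{2L}$. Let $t_0$ be the smallest number with $\PP(T(x,y)\le t_0)\ge\frac1L$. Then $t_0\le2\Theta(x-y)$, and the set
\[
\mathcal A:=\{\psi\in\R^V:\psi\text{ is good and }T^\psi(x,y)\le t_0\}
\]
has probability at least $\frac1{2L}$.

Write $\psi|_V=\Sigma^{1/2}Z$ with $Z$ standard Gaussian. Borell's inequality \cite{Borell} states that the $t$-neighborhood of a set of standard Gaussian measure $\PP(Z_1\le b)$ has measure at least $\PP(Z_1\le b+t)$. Hence for $t\ge C\sqrt{\log L}$, with probability at least $1-e^{-t^2/8}$ we have $\psi=\psi'+\Sigma^{1/2}\zeta$ for some $\psi'\in\mathcal A$ and $|\zeta|\le t$.

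Let $p_0'$ be the exponent conjugate to $p_0$. By (F1) and the discrete Hardy--Littlewood--Sobolev inequality, $v\cdot\Sigma v\le C(\sum_z|v(z)|^{p_0'})^{2/p_0'}$ for all $v\in\R^V$. By duality, the $\ell^{p_0}$-norm of $\Sigma^{1/2}\zeta$ is at most $Ct$. As $T$ is monotone, we may apply Lemma \ref{lem_perturb} to $\psi'$ and the positive part of $\Sigma^{1/2}\zeta$. This gives
\[
\PP\big(T(x,y)>t_0+\Delta(K)\Theta(x-y)\big)\le e^{-cK^2},\qquad\forall K\ge\log L.
\]
Consequently $\|(T(x,y)-t_0)_+\|_p\le2L^{-1/2}\Theta(x-y)$. On the other hand, $\PP(T(x,y)<t_0)\le\frac1L$, so $\|(t_0-T(x,y))_+\|_p\le2L^{-1/p}\Theta(x-y)$. Therefore
\begin{equation}\label{conc_p}
\|T(x,y)-\tau_u^V(x,y)\|_p\le CL^{-1/p}\Theta(x-y).
\end{equation}

It remains to remove (\ref{apriori}). The hypothesis of the proposition also holds at every $u'\le u$. The maximum over $z,z'\in V$ of $\|T(z,z')\|_p/\Theta(z-z')$ is continuous in $u'$. By (\ref{tau_init}), its limit as $u'\to-\infty$ is at most $1$. By (\ref{conc_p}), it takes no value in $(2,3]$. Hence (\ref{apriori}) holds.
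\end{proof}

Combining Proposition \ref{prop_conc} with (\ref{BK}) and H\"older's inequality, we obtain the following substitute for the BK inequality.

\begin{corollary}\label{cor_diagram}
Under the hypothesis of Proposition \ref{prop_conc}, for every $H$ with at most five edges,
\[
\Big\|\E^\psi\Big[\one_{H\text{ is realized}}\prod\nolimits_i[\alpha_{x_i}]^2\Big]\Big\|_4\le C\prod\nolimits_{ij}\Gamma(x_i-x_j).
\]
If the marks of some of the $x_i$ are prescribed, the bound holds with an extra factor $[s]^C$ for each prescribed value $s$.
\end{corollary}

\section{An approximate Riccati equation}\label{sec_riccati}

In this section we show that the derivative of $\tau_u$ is close to a multiple of $\tau_u\star\tau_u$.

\begin{proposition}\label{prop_riccati}
Under the hypothesis of Proposition \ref{prop_conc}, for all distinct $x,y\in V$,
\[
\Big|\partial_u\tau^V_u(x,y)-\beta'(u)\,\Omega^{-1}\sum_{z\in V}\tau^V_u(x,z)\tau_u^V(z,y)\Big|\le\epsilon\,e^{-cu^2}\,\Theta\star\Theta(x-y).
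\]
\end{proposition}

We abbreviate $\tau:=\tau^V_u$. The proof has two ingredients. The first says that the mark of an endpoint acts as a multiplicative factor.

\begin{lemma}\label{lem_endpoint}
For distinct $x,z\in V$ and $s\ge0$,
\[
\big\|g(x,1;z,s)-w(1)w(s)\Omega^{-1}\tau(x,z)\big\|_4\le\epsilon[s]^C\Omega^{-1}\Theta(x-z).
\]
\end{lemma}

\begin{proof}
Prescribe $\alpha_x=1$, and let $\cK$ be the cluster of $x$ in $V\setminus\{z\}$. Denote $I(s):=\E^\psi\sum_{v\in\cK,v\sim z}q(s,\alpha_v)$. By inclusion--exclusion over the edges at $z$,
\[
0\le I(s)-g(x,1;z,s)\le\sum\nolimits_{v,v'\sim z}\E^\psi\big[q(s,\alpha_v)q(s,\alpha_{v'})\one_{v,v'\in\cK}\big].
\]
If $v,v'\in\cK$, then for some $b$ the diagram with edges $xb$, $bv$, $bv'$ is realized. By (\ref{q_bound}), Corollary \ref{cor_diagram} and (\ref{maj}), the right-hand side has $L^4$-norm at most
\[
C[s]^2\Omega^{-2}\sum\nolimits_b\Gamma(x-b)\Theta(b-z)^2\le C[s]^2\Omega^{-2}\Theta(x-z),
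\]
where we used $\Theta^2\le C\Theta\Lambda$. Next, (Q2) implies $|q(s,t)-\frac{w(s)}{w(1)}q(1,t)|\le\epsilon[s]^2[t]^2\Omega^{-1}$. Hence
\[
\big\|I(s)-\tfrac{w(s)}{w(1)}I(1)\big\|_4\le\epsilon[s]^2\Omega^{-1}\sum\nolimits_{v\sim z}\Gamma(x-v)\le\epsilon[s]^2\Omega^{-1}\Theta(x-z).
\]
Thus $g(x,1;z,s)$ equals $\frac{w(s)}{w(1)}g(x,1;z,1)=w(1)w(s)\Omega^{-1}T(x,z)$ up to an admissible error. Proposition \ref{prop_conc} completes the proof.
\end{proof}

The second ingredient concerns cut vertices. For distinct $x,y,z\in V$, let $\Pi(z,s)$ be the probability that $x$ and $y$ are connected in $V$ but not in $V\setminus\{z\}$, given $\psi$, $\alpha_x=\alpha_y=1$ and $\alpha_z=s$.

\begin{lemma}\label{lem_cut}
For distinct $x,y\in V$ and $s\ge0$,
\[
\sum\nolimits_{z\in V\setminus\{x,y\}}\big\|\Pi(z,s)-g(x,1;z,s)g(z,s;y,1)\big\|_2\le C[s]^C\Omega^{-2}\,\Theta\star\Theta(x-y).
\]
\end{lemma}

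\begin{proof}
The BK inequality gives $\Pi(z,s)\le g(x,1;z,s)g(z,s;y,1)$. For the other direction, let $\cK$ be the cluster of $x$ in $V\setminus\{y,z\}$. Condition on $\cK$, on its marks, and on the edges inside $\cK\cup\{z\}$. The marks of the vertices outside $\cK\cup\{y,z\}$ are then independent, each being conditioned to have no open edge to $\cK$. The edges with no endpoint in $\cK$, and those between $y$ and $\cK$, remain unconditioned.

We sample this conditional law as follows. Let $\omega'$ be an independent copy of the model on $V\setminus\{x\}$, with the same $\psi$ and the same marks at $y$ and $z$. Denote its marks by $\alpha'$. Link each $v\notin\cK\cup\{z\}$ to each of its neighbors $v'\in\cK$, independently with probability $q(\alpha_{v'},\alpha'_v)$. Call $v$ \textit{blocked} if it belongs to $\cK$ or is linked to $\cK$. Finally, resample the marks of the blocked vertices outside $\cK\cup\{y\}$ from their conditional laws. The result has the required law, and it agrees with $\omega'$ on the unblocked vertices.

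The event defining $\Pi(z,s)$ occurs if $z$ has an open edge to $\cK$ and $\omega'$ contains an open path from $z$ to $y$ with no blocked vertex. Let $g'$ and $g''$ be the versions of $g(x,1;z,s)$ and $g(z,s;y,1)$ in which paths must avoid $y$ and $x$ respectively. Then $g'g''-\Pi(z,s)$ is at most the $\PP^\psi$-probability that there are $b,v,v'\neq z$ such that:
\begin{itemize}
\item the diagram with edges $xb$, $bz$, $bv'$ is realized in the original configuration;
\item the diagram with edges $zv$, $vy$ is realized in $\omega'$;
\item $v'=v$, or $v'$ and $v$ are linked.
\end{itemize}
We apply (\ref{q_bound}), Corollary \ref{cor_diagram} and the Cauchy--Schwarz inequality, and sum over $v'$ using (\ref{maj}). The $L^2$-norm of this probability is then at most
\begin{equation}\label{triangle_error}
C[s]^C\sum\nolimits_{b,v\neq z}\Gamma(x-b)\Gamma(b-z)\Gamma(b-v)\Gamma(z-v)\Gamma(v-y).
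\end{equation}
Moreover, $g(x,1;z,s)-g'$ is bounded by the probability of the diagram with edges $xy$, $yz$, and similarly for $g''$. The resulting errors are the terms $b=v=y$ and $b=v=x$ of (\ref{triangle_error}). Thus (\ref{triangle_error}) bounds the $z$-th summand in the lemma.

By (\ref{conv}), $\sum_{z\neq b,v}\Gamma(b-z)\Gamma(z-v)\le C\Omega^{-1}\Lambda(b-v)$. By (\ref{maj}), we have $\sum_v(\Gamma\Lambda)(b-v)\Gamma(v-y)\le C\Gamma(b-y)$, and for $x\neq y$ we have $\sum_b\Gamma(x-b)\Gamma(b-y)\le C\Omega^{-1}\Theta\star\Theta(x-y)$. These three bounds prove the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_riccati}]
Given $\psi$, the mark of $z$ has density $\varphi(s-\psi_z-u)$. Connections in $V\setminus\{z\}$ do not depend on this mark, and $\Pi(z,s)=0$ for $s<0$. Therefore
\[
\partial_u\tau(x,y)=\frac{\Omega}{w(1)^2}\sum_{z\in V\setminus\{x,y\}}\int_0^\infty\E\big[-\varphi'(s-\psi_z-u)\,\Pi(z,s)\big]\,ds.
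\]
If we replace $\Pi(z,s)$ by the deterministic quantity $w(1)^2w(s)^2\Omega^{-2}\tau(x,z)\tau(z,y)$, we obtain exactly the main term of the proposition. Note that $\|\varphi'(s-\psi_z-u)\|_2\le Ce^{-c(s-u)^2}$. By the Cauchy--Schwarz inequality and Lemmas \ref{lem_endpoint} and \ref{lem_cut}, the replacement costs at most
\[
\epsilon\,\Theta\star\Theta(x-y)\int_0^\infty[s]^Ce^{-c(s-u)^2}\,ds\le\epsilon\,e^{-cu^2}\,\Theta\star\Theta(x-y).\qedhere
\]
\end{proof}

\section{Induction on scales}\label{sec_induction}

We first give an overview. The exact solution of the Riccati equation started from $\tau$ is the Green's function of a killed random walk whose step distribution is proportional to $\tau$. We follow this solution until its total mass has grown by a large factor $M$. The local limit theorem then improves our bound on the step distribution, and the improvement absorbs the error in Proposition \ref{prop_riccati}. We repeat this procedure indefinitely.

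Let $\Phi(r):=r^{2-d-\sigma}\wedge r^{-d-m}$. For $\chi>0$ and $\ell\ge1$, define the regular function
\[
\Psi_{\chi,\ell}(x):=\chi\ell^{-d}\Phi(\jb x/\ell).
\]
For a function $\tau\ge0$ on $\Z^d$, we define its mass $\chi$, its length $\ell$ and its normalized Fourier transform by
\[
\chi:=\|\tau\|_{(1)},\qquad\ell^2:=\sum\nolimits_x\frac{|x|^2}{L^2}\frac{\tau(x)}{\Omega\chi},\qquad\widehat\tau(k):=\sum\nolimits_xe^{ik\cdot x}\frac{\tau(x)}{\Omega\chi}.
\]
We say that $\tau$ is \textit{admissible} if it is invariant under the lattice symmetries fixing $\bm0$, $\ell\ge1$, and
\begin{equation}\label{admissible}
\tau\le C_1\Psi_{\chi,\ell},\qquad|\widehat\tau(k)|\le\tfrac12\ \text{ for all }k\in[-\pi,\pi]^d\text{ with }|k|L\ell\ge C_1.
\end{equation}
For $\tau_{-\infty}$, the mass tends to $1$ and $\ell^2$ tends to $d/3$ as $L\to\infty$. By the explicit formula for the Dirichlet kernel, $\tau_{-\infty}$ is admissible for every sufficiently large $C_1$.

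\subsection{The exact solution}

\begin{lemma}\label{lem_walk}
One can choose $C_1\ge10d$ and $M\ge4$ so that $\tau_{-\infty}$ is admissible and the following holds. If $\tau$ is admissible, then $R:=\sum_{n\ge1}\big(\frac{1-1/M}\chi\big)^{n-1}\tau^{\star n}$ has mass $M\chi$ and length $\sqrt M\ell$, and
\[
R\le\tfrac18C_1\Psi_{M\chi,\sqrt M\ell},\qquad|\widehat R(k)|\le\tfrac14\ \text{ for all }k\in[-\pi,\pi]^d\text{ with }|k|L\sqrt M\ell\ge\tfrac12C_1.
\]
\end{lemma}

\begin{proof}
In this proof $C$ and $c$ may depend on $C_1$ but not on $M$, while $C_*$ denotes constants that depend on neither. Consider the walk on $(L\ell)^{-1}\Z^d$ whose step $X=x/(L\ell)$ has probability $\tau(x)/(\Omega\chi)$. Let $p_n(X)$ be $(L\ell)^d$ times its $n$-step distribution, and let $\widehat p$ be the characteristic function of one step. After normalization, $R$ is the law of this walk at an independent geometric time of mean $M$. This gives its mass and its length.

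A step is symmetric with covariance $I/d$, and $p_1(X)\le C_1\Phi(r)$, where $r:=|X|+1/\ell$. Hence its third moment is bounded, and $p_1$ is bounded in $L^s$ for some $s>1$. By the Hausdorff--Young inequality, a fixed power of $|\widehat p|$ has bounded integral over the dual torus. We claim that on this torus,
\begin{equation}\label{char}
1-|\widehat p(k)|\ge\tfrac1{4d}|k|^2\ \text{ if }|k|\le c,\qquad1-|\widehat p(k)|\ge c'\ \text{ otherwise}.
\end{equation}
The first bound is Taylor's formula. For $|k|\ge C_1$, the second is (\ref{admissible}). For $c\le|k|\le C_1$, it holds because the variance and $L^s$ bounds prevent the step from concentrating near the hyperplanes $\{k\cdot X\in\pi\Z\}$ (here we use that the mesh is small).

By Fourier inversion, the local limit theorem now holds uniformly over admissible $\tau$. That is, the difference between $n^{d/2}p_n(X)$ and the $N(0,I/d)$ density at $X/\sqrt n$ tends to $0$ uniformly as $n\to\infty$.

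Next, let $n$ be large and $|X|^2\ge n$, and fix a large constant $J$. The walks with a step longer than $|X|/J$ contribute at most $Cn\Phi(|X|)$ to $p_n(X)$. For the remaining walks, one half of the walk has displacement at least $|X|/2$. By Bennett's inequality this has probability at most $C(n/|X|^2)^{J/(2\sqrt d)}$, while the other half has density at most $Cn^{-d/2}$. We choose $J/\sqrt d\ge d+m+2$. We use this bound when $|X|/\sqrt n$ exceeds a large constant, and the local limit theorem otherwise. We find $n_1=n_1(C_1)$ such that for $n\ge n_1$,
\begin{equation}\label{pn}
p_n(X)\le C_*n^{-d/2}\big(1+|X|/\sqrt n\big)^{-d-m-1}+Cn\Phi(|X|)\one_{|X|^2\ge n}.
\end{equation}
For $n<n_1$, (\ref{3G}) gives $p_n(X)\le C\Phi(r)$.

We sum these bounds with weights $M^{-1}(1-1/M)^{n-1}$, and compare the result with
\[
Q:=M^{-d/2}\Phi(r/\sqrt M)=\begin{cases}M^{-1+\sigma/2}r^{2-d-\sigma}&\text{if }r\le\sqrt M,\\M^{m/2}r^{-d-m}&\text{if }r\ge\sqrt M.\end{cases}
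\]
The first term of (\ref{pn}) contributes at most $C_*M^{-1}(1+|X|)^{2-d}$, and also at most $C_*M^{m/2}|X|^{-d-m}$. Thus it contributes at most $C_*Q$. The second term contributes at most $CM^{-1}(|X|^2\wedge M)^2|X|^{-d-m}\one_{|X|\ge1}$, and the terms with $n<n_1$ at most $CM^{-1}\Phi(r)$. Since $m\ge4$, both are at most $CM^{-\sigma/2}Q$. Undoing the scaling, we get
\[
R\le(C_*+CM^{-\sigma/2})\Psi_{M\chi,\sqrt M\ell}.
\]
We now choose $C_1\ge16C_*$, and then $M$ large.

Finally, in the rescaled variables the Fourier transform of $R$ is $\widehat p/(1+(M-1)(1-\widehat p))$. If $|k|\sqrt M\ge C_1/2$, then $(M-1)(1-\widehat p(k))\ge3$ by (\ref{char}), since $C_1\ge10d$ and $M$ is large.
\end{proof}

\subsection{The induction}
We fix $C_1$ and $M$ as in Lemma \ref{lem_walk}. We then fix $C_2\ge1$ so large that $\tau_{-\infty}\le\frac12\Theta_*$ and
\begin{equation}\label{C2}
C_1(16MC_3C_2)^\sigma\le\tfrac14C_2.
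\end{equation}
Let $u_0:=-\infty$. Given $u_j$, let $\chi_j$ and $\ell_j$ be the mass and the length of $\tau_{u_j}$. We define $u_{j+1}$, $\Psi_j$ and $\Theta_j$ by
\[
\beta(u_{j+1})-\beta(u_j)=\frac{1-1/M}{\chi_j},\qquad\Psi_j:=C_1\Psi_{M\chi_j,\sqrt M\ell_j},\qquad\Theta_j:=\Psi_j\wedge\Theta_*.
\]

\begin{proposition}\label{prop_induction}
For every $j\ge0$, the number $u_{j+1}\le\bar u$ is well defined, $\Theta_j$ is a majorant, $\tau_{u_{j+1}}$ is admissible, and
\[
\tau_{u_{j+1}}\le\Theta_j,\qquad\Big|\frac{\chi_{j+1}}{M\chi_j}-1\Big|\le\epsilon,\qquad\Big|\frac{\ell_{j+1}^2}{M\ell_j^2}-1\Big|\le\epsilon.
\]
\end{proposition}

\begin{proof}
Assume that the statement holds for all indices smaller than $j$. The errors below depend on the induction hypothesis only through (\ref{admissible}), (\ref{chi_ell}) and the bound $\chi_{i+1}\ge2\chi_i$, so they do not accumulate.

The sum of $(1-1/M)/\chi_i$ over $i\le j$ is at most $1+o(1)$ as $L\to\infty$, uniformly in $j$. Hence $u_{j+1}\le\bar u$ exists. For $i\le j$, both $(\chi,\ell)=(\chi_i,\ell_i)$ and $(\chi,\ell)=(M\chi_i,\sqrt M\ell_i)$ satisfy
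\begin{equation}\label{chi_ell}
\chi^{1-\sigma/2}\le\ell^2\le d\chi^{1+\sigma/2}.
\end{equation}
It follows that $\Psi_j(\bm0)\ge1$, so $\Theta_j$ is a majorant. It also follows that
\begin{equation}\label{Psi_small}
\Psi_i(x)\le C_1(M\chi_i)^\sigma\jb x^{2-d},\qquad\forall i\le j.
\end{equation}
We will use $\Psi_j\star\Psi_j\le C\chi_j\Psi_j$ and
\begin{equation}\label{length_step}
\int_{u_j}^{u_{j+1}}\big(\beta'(u)+e^{-cu^2}\big)\,du\le C/\chi_j.
\end{equation}
For $j=0$, (\ref{length_step}) is clear. For $j\ge1$, it holds because $\beta'\asymp1$ on $[u_1,\bar u]$. For $u\in[u_j,u_{j+1}]$, let
\[
R_u:=\sum\nolimits_{n\ge1}(\beta(u)-\beta(u_j))^{n-1}\tau_{u_j}^{\star n}.
\]
Then $\partial_uR_u=\beta'(u)R_u\star R_u$, and $R_u\le\frac18\Psi_j$ by Lemma \ref{lem_walk}.

\textbf{Step 1: the upper bound.} Fix a finite $V$. Let $u^*$ be the largest $u\in[u_j,u_{j+1}]$ such that $\tau^V_u(x,y)\le\Theta_j(x-y)$ on $V\times V$. This is well defined since $\tau_{u_j}\le\frac18\Psi_j\wedge\Theta_*$. When $j=0$ we have $u^*>-\infty$, as $\tau_{-\infty}\le\frac12\Theta_0$. We will show that $\tau^V_{u^*}\le\frac12\Theta_j$. By continuity, this implies $u^*=u_{j+1}$.

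Let $E(u)$ be the maximum over $x,y\in V$ of $(\tau^V_u(x,y)-R_u(x-y))_+/\Psi_j(x-y)$. Then $E(u_j)=0$. For $u\le u^*$, Proposition \ref{prop_riccati} yields
\[
E(u)\le C\chi_j\int_{u_j}^u\big(\beta'(t)E(t)+\epsilon e^{-ct^2}\big)\,dt.
\]
By (\ref{length_step}) and Gr\"onwall's inequality, $E(u^*)\le\epsilon$. Hence $\tau^V_{u^*}\le\frac14\Psi_j$.

To compare with $\Theta_*$, fix distinct $x,y\in V$. Let $i$ be the least index in $\{0,\dots,j\}$ with $\chi_i\ge16C_3C_2\jb{x-y}^{2+\eta}$, and let $i:=j+1$ if there is none. Note that $i\ge1$. By Proposition \ref{prop_riccati}, for $1\le k\le j$ the increment of $\tau^V_u$ over $[u_k,u_{k+1}\wedge u^*]$ is at most $2\chi_k^{-1}\Theta_*\star\Theta_*$. Using (\ref{conv}), (\ref{Psi_small}) and the minimality of $i$, we obtain
\begin{align*}
\tau^V_{u^*}(x,y)&\le\Psi_{i-1}(x-y)+2C_3C_2^2\Lambda(x-y)\sum\nolimits_{i\le k\le j}\chi_k^{-1}\\
&\le C_1(16MC_3C_2)^\sigma\jb{x-y}^{2-d+(2+\eta)\sigma}+\tfrac14\Theta_*(x-y).
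\end{align*}
By (\ref{C2}) and $(2+\eta)\sigma\le\eta$, this is at most $\frac12\Theta_*(x-y)$. Thus $u^*=u_{j+1}$. Letting $V\uparrow\Z^d$, we get $\tau_{u_{j+1}}\le\Theta_j\wedge\frac14\Psi_j$.

\textbf{Step 2: the two-sided comparison.} Proposition \ref{prop_riccati} now applies on all of $[u_j,u_{j+1}]$. We integrate it and let $V\uparrow\Z^d$. Let $E'(u):=\sup_{x\neq\bm0}|\tau_u(x)-R_u(x)|/\Psi_j(x)$, which is finite. Since $\Psi_j(\bm0)\le C\chi_j$, the origin contributes at most $C\Omega^{-1}\chi_j\Psi_j$ to $|\tau_u\star\tau_u-R_u\star R_u|$. Hence
\[
E'(u)\le C\chi_j\int_{u_j}^u\big(\beta'(t)(E'(t)+\Omega^{-1})+\epsilon e^{-ct^2}\big)\,dt,
\]
and Gr\"onwall's inequality gives $E'(u_{j+1})\le\epsilon$. Summing over $x$, we find
\[
\Omega^{-1}\sum\nolimits_x\big(1+|x|^2(L\ell_j)^{-2}\big)\,|\tau_{u_{j+1}}(x)-R_{u_{j+1}}(x)|\le\epsilon\chi_j.
\]
Together with Lemma \ref{lem_walk}, this gives the estimates on $\chi_{j+1}$ and $\ell_{j+1}$, and the Fourier condition in (\ref{admissible}). The remaining condition follows from $\tau_{u_{j+1}}\le\frac14\Psi_j$.
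\end{proof}

\section{Critical exponents}\label{sec_exponents}

Let $u_c:=\lim_ju_j$. By Proposition \ref{prop_induction} and $\beta'\asymp1$, we have $u_c-u_j\asymp\chi_j^{-1}$ for $j\ge1$. In Section \ref{sec_bounds} we prove the bounds of Theorem \ref{thm_main} with $-u_c$ in place of $h_*$. In Section \ref{sec_sharp} we show that these two levels coincide. We write $\theta(u,N):=\PP_u(\cC\not\subset B(N))$.

\subsection{Bounds near $u_c$}\label{sec_bounds}
Let $u=u_c-\delta\in[u_j,u_{j+1}]$ with $j\ge1$, so that $\chi_j\asymp\delta^{-1}$. We apply Corollary \ref{cor_diagram} with the majorant $\Theta_j$ to a single edge and to a star with three edges, and let $V\uparrow\Z^d$. This gives
\begin{equation}\label{upper_moments}
\PP_u(\bm0\lr x)\le C\Gamma(x),\qquad\E_u|\cC|\le C\delta^{-1},\qquad\E_u|\cC|^2\le C\delta^{-3}.
\end{equation}
Letting $u\uparrow u_c$ in the first bound proves the two-point estimate in (\ref{thm_vol}).

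For a lower bound, let $\pi_x:=\PP^\psi(\alpha_x\ge1)$, and note that $\E[\pi_{\bm0}\pi_x]\ge c$. By Proposition \ref{prop_conc}, for $x\neq\bm0$,
\[
\PP_u(\bm0\lr x)\ge\sup_V\E[\pi_{\bm0}\pi_xg(\bm0,1;x,1)]\ge c\Omega^{-1}\big(\tau_{u_j}(x)-\epsilon\Theta_j(x)\big).
\]
By (\ref{admissible}), at least half of the mass of $\tau_{u_j}$ lies outside $B(cL\ell_j)$, and $\|\Theta_j\|_{(1)}\le C\chi_j$. Therefore
\begin{equation}\label{lower_moment}
\E_u|\cC\setminus B(cL\ell_j)|\ge c\chi_j.
\end{equation}
This proves (\ref{thm_chi}). From now on, constants may depend on $L$.

\textbf{An entropy bound.} Let $u'>u$, and let $\mathsf E$ be either $\{|\cC|\ge n\}$ or $\{\cC\not\subset B(N)\}$. Both events are determined in a finite box. Given $\psi$, explore the cluster of $\bm0$ in this box. The exploration reveals at most $(\Omega+1)|\cC|$ marks. By the chain rule, the relative entropy of its transcript at $u$ with respect to that at $u'$ is at most $\frac A2(u'-u)^2(\Omega+1)\E_u^\psi|\cC|$. Relative entropy dominates the squared Hellinger distance, and hence dominates $(\PP^\psi_{u'}(\mathsf E)^{1/2}-\PP_u^\psi(\mathsf E)^{1/2})^2$. Averaging over $\psi$, we get
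\begin{equation}\label{entropy}
\PP_{u'}(\mathsf E)\le2\PP_u(\mathsf E)+C(u'-u)^2\E_u|\cC|.
\end{equation}

\textbf{The volume.} Taking $u'=u_c+\delta$ in (\ref{entropy}) and using Markov's inequality, we have for small $\delta$,
\[
\PP_{u_c+\delta}(|\cC|\ge n)\le C(\delta n)^{-1}+C\delta.
\]
Letting $n\to\infty$ gives $\PP_{u_c+\delta}(|\cC|=\infty)\le C\delta$. Choosing $\delta\asymp n^{-1/2}$ gives $\PP_{u_c}(|\cC|\ge n)\le Cn^{-1/2}$. The latter bound implies $\E_u[|\cC|\wedge n]\le C\sqrt n$ for $u\le u_c$. By (\ref{upper_moments}), (\ref{lower_moment}) and the Cauchy--Schwarz inequality,
\[
c\delta^{-1}\le\E_u|\cC|\le C\sqrt n+C\big(\delta^{-3}\PP_{u_c}(|\cC|\ge n)\big)^{1/2}.
\]
Taking $\delta$ to be a small multiple of $n^{-1/2}$, we obtain the lower bound in (\ref{thm_vol}).

\textbf{The one-arm probability.} By (\ref{upper_moments}), $\Theta_j\le\Psi_j$ and (\ref{chi_ell}),
\[
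\theta(u,N)\le\sum\nolimits_{x\notin B(N)}\PP_u(\bm0\lr x)\le C\delta^{-1}\big(\delta^{-\frac12-\frac\sigma4}/N\big)^m.
\]
If $N\ge\delta^{-\frac12-\eta}$, then the right-hand side is at most $CN^{2-m\eta}\le CN^{-10}$. This proves (\ref{thm_far}). Now take $\delta=N^{-2/(1+2\eta)}$ and $u'=u_c$ in (\ref{entropy}). We obtain $\theta(u_c,N)\le C\delta\le CN^{-2+4\eta}$, which gives the upper bound in (\ref{thm_arm}) by monotonicity.

For the lower bound, let $j\ge1$ be minimal with $cL\ell_j\ge N$, where $c$ is the constant in (\ref{lower_moment}). Then $\chi_j\le CN^{2+\eta}$ by (\ref{chi_ell}). The second moment method, with (\ref{upper_moments}) and (\ref{lower_moment}), gives
\[
\theta(u_j,N)\ge c\chi_j^{-1}\ge cN^{-2-\eta}.
\]
If $\delta\ge0$ is small and $N\le\delta^{-\frac12+\eta}$, then $u_c-u_j\ge cN^{-2-\eta}\ge\delta$. Hence the same bound holds at $u_c-\delta$, which completes the proof of (\ref{thm_arm}).

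\subsection{Identification of the critical level}\label{sec_sharp}
We have shown that there is no percolation at $u_c$. To finish the proof of Theorem \ref{thm_main}, it remains to show that there is percolation at every $u>u_c$.

For $\lambda\le1$, let $\PP_{u,\lambda}$ denote the model with the rule $\lambda q$. When $\lambda$ is close to $1$, this rule satisfies our assumptions with $\sqrt\lambda w$ in place of $w$. All previous estimates then hold uniformly in $\lambda$, with a threshold $u_c(\lambda)$. Fix $u'\in(u_c,u)$. If $u_c(\lambda)\ge u'$ for all $\lambda<1$ close to $1$, then (\ref{upper_moments}) bounds $\E_{u_c,\lambda}|\cC|$ uniformly in $\lambda$. Letting $\lambda\uparrow1$ would give $\E_{u_c}|\cC|<\infty$, contrary to (\ref{lower_moment}). Hence there is $\lambda_0\in(\frac12,1)$ with
\begin{equation}\label{infinite_chi}
\E_{u',\lambda_0}|\cC|=\infty.
\end{equation}
Parametrize the segment from $(u',\lambda_0)$ to $(u,1)$ by $t\in[0,1]$. Let $f_N(t)$ be the probability of $\{\cC\not\subset B(N)\}$ along this segment, and let $\mathfrak m_N:=N^{-1}(1+\sum_{n\le N}f_n)$. The following inequality is a version of the one in \cite{Mui}. Its constants may depend on the segment.

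\begin{lemma}\label{lem_osss}
There exist $C,c>0$ such that $f_N(1-f_N)\le C\mathfrak m_N^c\,f_N'$ for all $N\ge1$.
\end{lemma}

\begin{proof}
The OSSS inequality \cite{OSSS} (see also \cite{DM}) concerns an event that depends on independent coordinates and is determined by a randomized algorithm. It bounds the variance of its indicator by $\sum_i\mathrm{Rev}_i\,\mathrm{Inf}_i$. Here $\mathrm{Rev}_i$ is the probability that the algorithm reveals the coordinate $i$, and $\mathrm{Inf}_i$ is the probability that resampling this coordinate changes the indicator.

Take $r\ge L$ as in (F3). Our coordinates are the $W_y$, the $U_e$, and the second field of (F3) on $B(N+L)$, regarded as a single coordinate. The algorithm first reveals the latter. It then picks $n$ uniformly from $\{1,\dots,N\}$ and explores the clusters of the shell $B(n+L)\setminus B(n)$ inside $B(N+L)$. A coordinate $W_y$ or $U_e$ is revealed only if some vertex within $\ell^\infty$-distance $2r$ of it is connected to the shell. This has probability at most $Cr^d\mathfrak m_N$.

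The influences of the $U_e$ sum to at most $2\partial_\lambda f_N$ by Russo's formula. Let $D_z\ge0$ be the derivative of $f_N$ with respect to a shift of $\phi_z$, so that $\sum_zD_z=\partial_uf_N$. We apply the Gaussian inequality $\E|F-\E F|\le C\E|\nabla F|$ to smooth increasing approximations of the indicator. The derivatives converge in mean because $\phi$ is non-degenerate by (F2). We find that the influence of $W_y$ is at most $C\sum_z|k(z-y)|D_z$, and that of the second field is at most $Cr^{-c/2}\partial_uf_N$. Since $\sum_z|k(z)|\le Cr^{d/2}$, we conclude that
\[
f_N(1-f_N)\le C\big(r^{3d/2}\mathfrak m_N+r^{-c/2}\big)(\partial_u+\partial_\lambda)f_N.
\]
Taking $r\asymp\mathfrak m_N^{-1/(2d)}$ proves the lemma.
\end{proof}

Suppose that there is no percolation at $t=1$. We use the iteration of Menshikov \cite{Men}. Let $g_0>0$ be small, and choose $N_0$ with $f_{N_0}(1)\le g_0$. Set $t_0:=1$ and
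\[
g_{k+1}:=g_k^2,\qquad N_{k+1}:=\lceil N_k/g_k\rceil,\qquad t_{k+1}:=t_k-C'g_k^c\log(1/g_k).
\]
If $f_{N_k}(t_k)\le g_k$, then $\mathfrak m_{N_{k+1}}\le3g_k$ on $[0,t_k]$. For large $C'$, Lemma \ref{lem_osss} then gives $f_{N_{k+1}}(t_{k+1})\le g_{k+1}$. If $g_0$ is small enough, all $t_k$ exceed $\frac12$. Since $N_{k+1}\le Cg_k^{-3}$, we obtain $\mathfrak m_N\le CN^{-1/3}$ on $[0,\frac12]$.

One more application of Lemma \ref{lem_osss} yields $f_N(0)\le Ce^{-cN^c}$, which contradicts (\ref{infinite_chi}). Thus $h_*=-u_c$, and the proof of Theorem \ref{thm_main} is complete. \qed

\subsection{Proof of Proposition \ref{prop_converse}}
Let $N$ be large, and let $F$ be a fixed smooth bump function rescaled so that it equals $1$ on $B(N+L)$. Its squared Cameron--Martin norm is at most
\[
C\int_{[-\pi,\pi]^d}|k|^{d-a}\Big|\sum\nolimits_xF(x)e^{ik\cdot x}\Big|^2dk\le CN^a.
\]
The Cameron--Martin formula and the Cauchy--Schwarz inequality then give
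\[
\theta_{h_*}(N)\le\theta_{h_*+\delta}(N)^{1/2}\exp(C\delta^2N^a).
\]
Take $\delta=N^{-2/(1+2\eta)}$. Since $a(\frac12+\eta)<2$, the exponential stays bounded. Item (3) would now imply $cN^{-2-\eta}\le CN^{-5}$ for all large $N$, which is false. \qed

\subsection{Examples, and proof of Corollary \ref{cor_gff}}\label{sec_examples}

\textbf{Fields with a prescribed decay.} Let $\xi$ and $W^j$ ($j\ge1$) be independent standard white noises on $\Z^d$, and set
\[
\phi_x:=\xi_x+\sum\nolimits_{j\ge1}2^{-aj/2}|B(2^j)|^{-1/2}\sum\nolimits_{y\in B(2^j)}W^j_{x+y}.
\]
This field satisfies (F1)--(F3), and its covariance is of order $(1+|x|)^{-a}$. For $a<d$, the term with $2^j\asymp|k|^{-1}$ shows that its spectral density is at least $c|k|^{a-d}$.

\textbf{Free fields.} Let $D$ be the uniform distribution on the neighbors of $\bm0$, for either the nearest-neighbor graph or $(\Z^d,\sim)$. Let $\phi$ have covariance $(I-D)^{-1}$. For $(\Z^d,\sim)$, the standard bound $D^n(x)\le CL^{-d}n^{-d/2}e^{-c|x|^2/(nL^2)}$ gives (F1) with $a=d-2$, uniformly in $L$. The nearest-neighbor case is classical. The spectral density is at least $\frac12$, which gives (F2).

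For (F3), write $(I-D)^{-1}=\frac12\sum_{n\ge0}P^n$ with $P:=\frac12(I+D)$, as in \cite{DGRS}. The kernel $P$ is the covariance of a normalized sum of i.i.d.\ Gaussian variables attached to the edges at a vertex. Hence each $P^n$ is the covariance of a moving average of range at most $CnL$. The terms with $n>N$ have total variance at most $CN^{1-d/2}$.

\begin{proof}[Proof of Corollary \ref{cor_gff}]
The restriction of the GFF on $\mathbb G_L$ to $\Z^d$ has covariance $(I-D)^{-1}$, with $D$ uniform on the $\Omega$ neighbors. Given this restriction, the values along the subdivided edges are independent bridges of the standard Gaussian random walk with $\Omega$ steps. The level-set thus induces on $\Z^d$ the model (\ref{model}), where $q(s,t)$ is the probability that the bridge from $s$ to $t$ stays non-negative. The volumes of a cluster in $\mathbb G_L$ and in $\Z^d$ differ by a factor of at most $\Omega^2$.

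By the local limit theorem of Caravenna and Chaumont \cite[Section 5]{CC}, $\Omega q(s,t)\to w(s)w(t)$ locally uniformly on $[0,\infty)^2$. Here $w(s)\asymp1+s$ is the renewal function of the ladder heights of the walk. We claim that
\begin{equation}\label{ballot}
q(s,t)\le C(1+s)(1+t)/\Omega\quad\text{and}\quad q(1,t)\ge c\big(1\wedge(1+t)/\Omega\big).
\end{equation}
Together with the convergence, these bounds imply (Q1) and (Q2).

For $t\ge1$, the lower bound follows from the Brownian bridge estimate $q(1,t)\ge1-e^{-2t/\Omega}$. For $t\le1$, it follows from $q(1,t)\ge q(1,0)\ge c/\Omega$.

For the upper bound, assume $s\le t$. We use the gambler's ruin estimate: a standard Gaussian walk with drift $v\ge0$ started from $s$ stays non-negative for $n$ steps with probability at most $C(1+s)(v+n^{-1/2})$. Suppose first that $t\ge\sqrt\Omega$. The first half of the bridge has density at most $2$ with respect to the walk with drift $(t-s)/\Omega$, and the bound follows. Suppose next that $t\le\sqrt\Omega$. Requiring positivity only in the first and last thirds, we see that the transition density of the killed walk is at most $C(1+s)(1+t)\Omega^{-3/2}$. The free transition density is at least $c\Omega^{-1/2}$. This proves (\ref{ballot}).

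When $d>6$, Theorem \ref{thm_main} now applies with $a=d-2>4$. When $3\le d\le5$, the spectral density is at least $c(L)|k|^{-2}$, and Proposition \ref{prop_converse} applies with $a=d-2<4$.
\end{proof}

\end{document}
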